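\documentclass[a4paper]{article}

\usepackage[hidelinks]{hyperref}
\usepackage{mathtools,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\I}{\mathbf 1}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D'}
\newcommand{\Ww}{\mathcal W}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dual}[1]{\langle #1\rangle}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{Mixing of moving $\phi^4$ measures under the nonlinear wave equation on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

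\begin{document}
\maketitle

\begin{abstract}
We study the long-time behaviour of the Wick-ordered nonlinear wave equation on $\R^2$, without damping or noise.
Its Gibbs measures are labelled by a drift velocity $v$ with $|v|<1$.
We show that for every $v\neq0$ each pure phase is mixing of all orders and has absolutely continuous spectrum.
Under a mass gap, every absolutely continuous initial law returns to equilibrium in total variation on windows of radius $o(t)$.
The main step is to prove that the equilibrium solution restricts to the $\phi^4$ measure on every spacelike surface.
The case $v=0$ remains open.
\end{abstract}

\section{Introduction}

Gibbs measures entered the theory of dispersive PDEs through the work of Lebowitz, Rose, and Speer \cite{LRS} and Bourgain \cite{Bourgain}, and have mostly served as a tool for constructing global solutions.
In statistical mechanics, invariance is only the first question.
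One also expects an infinite system to return to equilibrium after a disturbance, although its dynamics is deterministic and reversible.

We study this question for the nonlinear wave equation
\begin{equation}\label{eq:nlw}\tag{NLW}
\partial_{tt}u+(m^2-\Delta)u+\wick{P'(u)}=0,\qquad m^2>0,
\end{equation}
on the spatial domain $\R^2$.
Here $P$ is a real polynomial of even degree with positive leading coefficient.
The main example is $P(y)=\lambda y^4/4$.
For it, Barashkov and Laarne \cite{BL} constructed a global flow that preserves the product of an infinite-volume $\phi^4$ measure and white noise.

The equation conserves the momentum $\Pi=-\int\partial_tu\,\nabla u$ as well as the energy $H$.
Its equilibrium states therefore have the formal densities $\exp(-\beta(H-v\cdot\Pi))$, where $|v|<1$ is the drift velocity.
We keep the renormalization in \eqref{eq:nlw} fixed, and it matches the inverse temperature $\beta=\gamma\coloneqq(1-|v|^2)^{-1/2}$.
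Completing the square in $H-v\cdot\Pi$ leads to the following definition.

\begin{definition}[Moving Gibbs measure]\label{def:moving}
Let $A_v$ be the linear map of $\R^2$ that dilates by $\gamma$ along $v$ and fixes $v^\perp$. Put
\begin{equation}\label{eq:Pv}
P_v\coloneqq\exp\Big({-\frac{\delta_v}2}\partial_y^2\Big)P,\qquad \delta_v\coloneqq\frac1{2\pi}\log\frac{1+\gamma}2 .
\end{equation}
Let $\phi$ be sampled from a Gibbs measure $\mu$ for the polynomial $P_v$, and let $\xi$ be an independent white noise. We denote by $\vec\mu_v$ the law of
\[
u_0=\phi\circ A_v,\qquad u_1=-v\cdot\nabla u_0+\gamma^{-1/2}\xi .
\]
\end{definition}

For the $\phi^4$ model, \eqref{eq:Pv} is a finite shift of the mass.
Gibbs measures, and the words \emph{pure} and \emph{massive} below, are explained in Section~\ref{sec:intro gibbs}.
Pure Gibbs measures exist for every $P$ and $v$.
Our main result can be stated as follows:

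\begin{theorem}[Mixing]\label{thm:mixing}
Let $0<|v|<1$, and let $\mu$ be a pure Gibbs measure for $P_v$.
Then \eqref{eq:nlw} has a unique global solution for $\vec\mu_v$-almost all data, and its flow $\Phi_t$ preserves $\vec\mu_v$.
For all bounded measurable $f_1,\dots,f_k$,
\[
\int\prod_{j=1}^k f_j\circ\Phi_{t_j}\diff\vec\mu_v\to\prod_{j=1}^k\int f_j\diff\vec\mu_v
\qquad\text{as }\min_{i\neq j}|t_i-t_j|\to\infty .
\]
The flow has absolutely continuous spectrum on the mean-zero functions in $L^2(\vec\mu_v)$.
\end{theorem}

In particular the flow is ergodic: every measurable conserved quantity is almost surely constant.
Solutions are defined in Definition~\ref{def:solution}.
With a mass gap the convergence is much stronger.

\begin{theorem}[Return to equilibrium]\label{thm:return}
Assume in addition that $\mu$ is massive.
Let the data have law $f\vec\mu_v$, where $f$ is any probability density.
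Let $d(t,R)$ be the total variation distance between the law of $(u(t),\partial_tu(t))$ and $\vec\mu_v$, both restricted to the ball $B_R$. Then
\[
d(t,R_t)\to0\quad\text{as } t\to\infty,\qquad\text{whenever }R_t=o(t).
\]
If $f$ is a Lipschitz function of finitely many $\dual{u_0,h_i}$ with $h_i\in C_c^\infty(\R^2)$, then $d(t,R)\lesssim(R/t)^{1/2}$ for all $R,t\geq1$.
\end{theorem}

The window cannot be enlarged to the light cone.
The state on $B_{t+R}$ at time $t$ determines the data on $B_R$, so $d(t,t+R)\geq d(0,R)$.

Both theorems rest on an exact formula for the law of the equilibrium solution on a curved surface.
It needs no symmetry or growth assumption on the Gibbs measure.

\begin{theorem}[Invariance on spacelike surfaces]\label{thm:surfaces}
Let $\phi$ be sampled from any Gibbs measure for $P$, and let $\xi$ be an independent white noise.
Then \eqref{eq:nlw} almost surely has a unique global solution $u$ with data $(\phi,\xi)$.
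Let $\tau\in C^\infty(\R^2)$ satisfy $|\nabla\tau|<1$.
Then $s\mapsto u(\tau(\cdot)+s,\cdot)$ is almost surely in $C^1(\R;\Dd(\R^2))$, and
\begin{equation}\label{eq:surface law}
\big(u(\tau(\cdot),\cdot),\ \partial_tu(\tau(\cdot),\cdot)\big)\overset{\mathrm{law}}{=}\big(\phi,\ (1-|\nabla\tau|^2)^{-1/2}\xi\big).
\end{equation}
\end{theorem}

For constant $\tau$ this is invariance in the usual sense.
The proofs proceed in four steps:
\begin{enumerate}
\item We write \eqref{eq:nlw} as an evolution along a spacelike foliation. Integration by parts shows that the measures in \eqref{eq:surface law} solve its Liouville equation.
\item A superposition principle gives random solutions with these marginals. Wick powers turn out not to depend on the foliation, so a uniqueness theorem shows that all foliations give the same solution.
\item Taking $\tau$ linear, we identify $\vec\mu_v$ with a Lorentz transform of a state at rest. Time evolution becomes translation along a ray that leaves the time axis.
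\item The state at rest is invariant under rotations. A small rotation hardly changes an observable near the origin, but it moves a distant one very far. This turns decorrelation in space into decorrelation along the ray.
\end{enumerate}

\begin{remark}[The state at rest]\label{rem:rest}
We do not prove ergodicity for $v=0$, which is the state considered in \cite{BL}.
Rotations fix the time axis, so the last step fails there.
For a pure state at rest we do show that correlations decay in space uniformly in time (Theorem~\ref{thm:abstract mixing}).
Hence $\Phi_t$ followed by translation by $wt$ is mixing of all orders for every $w\neq0$, however small.
What we cannot exclude is a memory of the disturbance that stays forever where it was made.
\end{remark}

\subsection{The Gibbs measures}\label{sec:intro gibbs}

Let $\nu$ be the Gaussian free field on $\R^2$ with covariance $(m^2-\Delta)^{-1}$.
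A \emph{Gibbs measure for $P$} is a solution of the Dobrushin--Lanford--Ruelle (DLR) equations in the sense of Guerra, Rosen, and Simon \cite[Section~VII]{GRS}.
That is, on every closed square $S$ it has a density of the form
\begin{equation}\label{eq:dlr}
\psi_S(\phi)\exp\Big({-\int_S\wick{P(\phi)}\diff x}\Big)
\end{equation}
with respect to $\nu$, where $\psi_S$ is measurable with respect to the field on $\partial S$.

We call a Gibbs measure \emph{pure} if it is invariant under translations and rotations, and ergodic under translations.
Fr\"ohlich and Simon \cite{FS} constructed, for every polynomial bounded from below, Gibbs measures that satisfy the Osterwalder--Schrader axioms including clustering.
These are pure, so Theorem~\ref{thm:mixing} applies at every coupling.

We call a pure Gibbs measure \emph{massive} if $\dual{\phi,h}$ is square-integrable for all $h\in C_c^\infty$, and there is $M>0$ such that
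\begin{equation}\label{eq:gap}
|\Cov_\mu(f,g)|\leq e^{-Md}\norm f_{L^2}\norm g_{L^2}
\end{equation}
whenever $f$ and $g$ depend on the field in two half-planes at distance $d$.
For a reflection positive measure, \eqref{eq:gap} follows from a mass gap, since the Osterwalder--Schrader norm is bounded by the $L^2$ norm.
It holds for example at weak coupling, by Glimm, Jaffe, and Spencer \cite{GJS}.

These existence results only supply examples. The proofs use nothing but the definitions.

\subsection{Previous literature and extensions}

Invariance for \eqref{eq:nlw} on the torus is due to Oh and Thomann \cite{OT}.
On the plane it was proved in \cite{BL}, and by Oh, Tolomeo, Wang, and Zheng \cite{OTWZ} for the equation with damping and noise.
Both works take limits of periodic measures.
With damping and noise, ergodicity and convergence rates are known; see Tolomeo \cite{Tolomeo} and Barashkov, Di~Ges\`u, and Laarne \cite{BDL}.

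Much less is known without noise.
McKean and Vaninsky \cite{MV} constructed the equilibrium dynamics in one dimension and conjectured that it is ergodic on the line.
McKean \cite{McKean} proved this for the integrable sinh-Gordon equation.
Convergence to equilibrium is known for the linear Klein--Gordon equation \cite{DKKS}, and for a finite system coupled to a linear field \cite{JP}.
We know of no earlier mixing theorem for a translation-invariant nonlinear wave equation without noise in more than one space dimension.

The closest work concerns quantum systems, and the idea of looking along moving rays comes from there.
J\"akel, Narnhofer, and Wreszinski \cite{JNW} used Lorentz boosts to find states with a weak mixing property arbitrarily close to a thermal state of a relativistic field.
Doyon \cite{Doyon} and Ampelogiannis and Doyon \cite{AD} proved that time averages in lattice models converge along almost every ray, and \cite{AD} asks about boosted states in the continuum.
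Rotations give us every nonzero velocity, remove the time average, and yield rates.
Our use of them is a form of the Mautner phenomenon, and the induction for higher orders follows Mozes \cite{Mozes}.
Like those arguments, it does not depend on the dynamics being chaotic.

Theorem~\ref{thm:surfaces} is a rigorous form of an observation from thermal field theory: classical correlations at spacelike separation do not depend on time \cite{CH}.
The superposition principle we use is due to Ambrosio and Trevisan \cite{AT}.
It has been applied to Gibbs measures by Ammari, Farhat, and Sohinger \cite{AFS}.

Besides the case $v=0$, it would be interesting to treat the $\phi^4_3$ model.
Section~\ref{sec:mixing} would need only minor changes, but the Wick calculus below is two-dimensional.

\subsection{Outline and notation}

Sections~\ref{sec:holder} and~\ref{sec:wick} collect the analytic and stochastic tools.
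We prove Theorem~\ref{thm:surfaces} in Section~\ref{sec:surfaces} and apply it to Lorentz transformations in Section~\ref{sec:lorentz}.
Theorems~\ref{thm:mixing} and~\ref{thm:return} are proved in Section~\ref{sec:mixing}.

\begin{itemize}
\item $B_R=B(0,R)$ is an open ball, and $D_R\coloneqq\{(t,x)\colon|t|+|x|<R\}$.
\item $\Box\coloneqq\partial_{tt}-\Delta$, and $\Cc^s\coloneqq B^s_{\infty,\infty}$ is the H\"older--Besov space.
\item We fix $\kappa=1/10$ and $q=10$.
\item A \emph{mollifier} is $\eta\in C_c^\infty(\R^2)$ with integral one, and $\eta_\varepsilon\coloneqq\varepsilon^{-2}\eta(\cdot/\varepsilon)$. We fix a radial mollifier $\rho$.
\item Limits $\varepsilon\to0$ are taken along $\varepsilon=2^{-j}$.
\end{itemize}

\section{H\"older spaces}\label{sec:holder}

We measure the nonlinear part of the solution in space-time H\"older spaces, because these do not single out a time coordinate.
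We use the standard product estimate \cite[Section~2.8]{BCD}
\begin{equation}\label{eq:product}
\norm{fg}_{\Cc^{-\kappa}}\lesssim\norm f_{\Cc^{-\kappa}}\norm g_{\Cc^{1/4}} .
\end{equation}

\begin{definition}[Foliation]
A \emph{foliation} is a smooth function $T\colon\R\times\R^2\to\R$ with $|\nabla_xT|<1$ and $\partial_\theta T>0$, such that $(\theta,x)\mapsto(T(\theta,x),x)$ is a diffeomorphism of $\R^3$.
A distribution $f$ on $\R^3$ belongs to $\Ww(T)$ if its pullback $f_\theta(x)\coloneqq f(T(\theta,x),x)$ is in $L^q_\loc(\R;\Cc^{-\kappa}_\loc(\R^2))$.
For the flat foliation $T(\theta,x)=\theta$ we write $\Ww$.
\end{definition}

\begin{lemma}[Embedding and products]\label{thm:embedding}
If $f\in\Ww(T)$, then $f\in\Cc^{-1/5}_\loc(\R^3)$.
If also $w\in\Cc^{3/10}_\loc(\R^3)$, then the product $f_\theta w_\theta$ defines an element of $\Ww(T)$.
As a distribution it depends only on $f$ and $w$, and not on $T$.
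\end{lemma}
\begin{proof}
For $0<s<1$, a distribution is in $\Cc^{-s}_\loc$ if and only if its pairings with $L^1$-normalized $C^1$ bumps of scale $r\leq1$ are locally uniformly $O(r^{-s})$.
This condition is preserved by diffeomorphisms.
In the coordinates $(\theta,x)$ such a pairing is bounded by
\[
r^{-1}\int_{|\theta-\theta_0|<r}r^{-\kappa}\norm{\zeta f_\theta}_{\Cc^{-\kappa}}\diff\theta\lesssim r^{-\kappa-1/q}=r^{-1/5},
\]
where $\zeta$ is a spatial cutoff.
For the product, take smooth $w_j\to w$ in $\Cc^{1/4}_\loc(\R^3)$.
The distributions $fw_j$ do not depend on $T$, and by \eqref{eq:product} they converge in $\Ww(T)$ to the product on the leaves.
\end{proof}

The retarded fundamental solution of $\Box+m^2$ is the function
\[
K(t,x)=\I_{\{|x|<t\}}\frac{\cos\big(m\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}} .
\]

\begin{lemma}[Smoothing]\label{thm:kernel}
For $0\leq t\leq R$ we have $\norm{K(t)*f}_{\Cc^{1/4}}\lesssim_R\norm f_{\Cc^{-\kappa}}$.
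If $f\in\Cc^{-1/5}_\loc(\R^3)$ is supported in $\{t\geq0\}$, then $K*f\in\Cc^{3/10}_\loc(\R^3)$.
\end{lemma}
\begin{proof}
Put $\sigma=t-|x|$. Inside the cone, and for bounded $t$, we have
\[
|K|\lesssim t^{-1/2}\sigma^{-1/2},\qquad|\nabla_{t,x}K|\lesssim t^{-1/2}\sigma^{-3/2},
\]
and the area element in $x$ is at most $2\pi t\diff\sigma$.
Let $h\in\R^3$ with $|h|\leq1$.
We use the first bound where $\sigma\leq4|h|$ and the second one elsewhere, to get
\[
\sup_{t\leq R}\int_{\R^2}|K((t,x)+h)-K(t,x)|\diff x\lesssim_R|h|^{1/2}.
\]
Hence $K(t)$ is bounded in $B^{1/2}_{1,\infty}(\R^2)$, and $\zeta K\in B^{1/2}_{1,\infty}(\R^3)$ for $\zeta\in C_c^\infty(\R^3)$.
By Young's inequality on each Littlewood--Paley block, convolution with such a kernel maps $\Cc^s$ to $\Cc^{s+1/2}$.
In the second claim only compact parts of $K$ and $f$ contribute on a given compact set.
\end{proof}

\begin{lemma}[Duhamel formula]\label{thm:duhamel}
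Let $T$ be a foliation with $T(\theta,x)=\theta$ for $|\theta|\leq1$.
Suppose that $(\Box+m^2)u=-f$ with $f\in\Ww(T)$, and that $u$ is $C^1$ in time near $t=0$ with values in $\Dd(\R^2)$.
Let $z$ solve the linear equation with the data $(u(0),\partial_tu(0))$.
Then $u=z+w$, where
\[
w=-K*(\I_{\{t>0\}}f)-\check K*(\I_{\{t<0\}}f)\in\Cc^{3/10}_\loc(\R^3)
\]
and $\check K(t,x)\coloneqq K(-t,x)$.
\end{lemma}
\begin{proof}
The difference $u-z$ has zero data, so $(\Box+m^2)(\I_{\{t>0\}}(u-z))=-\I_{\{t>0\}}f$.
We convolve with $K$, and argue in the same way for $t<0$.
Since $\I_{\{\pm t>0\}}f\in\Ww(T)$, the regularity follows from Lemmas~\ref{thm:embedding} and~\ref{thm:kernel}.
\end{proof}

\section{Wick powers}\label{sec:wick}

For a polynomial $Q$ we write $Q(y;c)\coloneqq\exp(-\frac c2\partial_y^2)Q(y)$.
The monomial $y^k$ gives the Hermite polynomial $H_k(y;c)$, and
\begin{equation}\label{eq:taylor}
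Q(y+w;c)=\sum_{j\geq0}\frac1{j!}Q^{(j)}(y;c)\,w^j .
\end{equation}
For a mollifier $\eta$, let $c^\eta_\varepsilon$ be the variance of $(\eta_\varepsilon*\phi)(0)$ under $\nu$. We abbreviate $c_\varepsilon\coloneqq c^\rho_\varepsilon$.

\subsection{Gaussian free field}

Let $C_0$ be the kernel of $(m^2-\Delta)^{-1}$. The following estimate is standard; compare \cite[Appendix~A]{BL}.

\begin{lemma}[Wick powers of the free field]\label{thm:gff}
Let $\eta$ be a mollifier, $\zeta\in C_c^\infty(\R^2)$, $k\geq1$, and $p<\infty$.
Then $H_k(\eta_\varepsilon*\phi;c_\varepsilon^\eta)$ converges to a limit $\wick{\phi^k}$, and for some $b>0$
\[
\big\|\zeta\big(H_k(\eta_\varepsilon*\phi;c^\eta_\varepsilon)-\wick{\phi^k}\big)\big\|_{L^p(\nu;\,\Cc^{-\kappa})}\lesssim\varepsilon^b .
\]
\end{lemma}
\begin{proof}
We have $\nabla C_0\in L^1$ and $C_0\in L^r$ for all $r<\infty$.
By interpolation, mollifying $C_0$ at scales at most $\varepsilon$ changes it in $L^r$ by a positive power of $\varepsilon$.
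By Wick's theorem, the difference $Y$ of two consecutive approximations is then a stationary field whose covariance has $L^r$ norm $O(\varepsilon^{b'})$, with $b'=b'(r,k)>0$.
Its Littlewood--Paley blocks therefore satisfy $\E|\Delta_jY(x)|^2\lesssim2^{2j/r}\varepsilon^{b'}$.
We take $r$ large and conclude by hypercontractivity and Besov embedding.
\end{proof}

\subsection{Independence of the foliation}

We say that a distribution $u$ \emph{has Wick powers along $(T,\eta)$} if $u\in\Ww(T)$ and, for every $k$, the functions $H_k(\eta_\varepsilon*u_\theta;c_\varepsilon^\eta)$ converge in $\Ww(T)$.
Here the convolution is in $x$, on each leaf.

\begin{theorem}[Covariance of Wick powers]\label{thm:covariance}
Let $z$ solve $(\Box+m^2)z=0$ with random data.
Assume that on every ball the law of the data is absolutely continuous with respect to the product of $\nu$ and white noise.
Let $w$ be any random element of $\Cc^{3/10}_\loc(\R^3)$.
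Then for each $(T,\eta)$, the field $u=z+w$ almost surely has Wick powers along $(T,\eta)$.
As distributions on $\R^3$, they almost surely do not depend on $(T,\eta)$.
\end{theorem}
\begin{proof}
Let us first assume that the data is exactly Gaussian and $w=0$.
The covariance of $z$ is the Fourier transform of $\cos(t\omega_k)/\omega_k^2$, where $\omega_k^2=m^2+|k|^2$. Differentiating in $t$ gives
\[
C(t,x)=C_0(x)-\int_0^{|t|}K(s,x)\diff s
=C_0(x)-\frac1{2\pi}\int_0^{\sqrt{(t^2-|x|^2)_+}}\frac{\cos(mr)}{\sqrt{r^2+|x|^2}}\diff r .
\]
This formula has three consequences:
\begin{itemize}
\item $C$ is continuous on $\{x\neq0\}$;
\item $|C(t,x)|\lesssim\ell(x)\coloneqq\log(2+1/|x|)$ for bounded $t$;
\item $C(t,x)=C_0(x)$ if $|t|\leq|x|$.
\end{itemize}
By the first two, the traces $z_\theta$ on the leaves exist and are mean-square continuous in $\theta$ after testing in $x$.
By the third, each $z_\theta$ has law $\nu$, since distinct points of a leaf are spacelike separated.
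The rate in Lemma~\ref{thm:gff} is summable over $\varepsilon=2^{-j}$.
Hence, by Fubini, $z$ almost surely has Wick powers along $(T,\eta)$.

Now take two pairs $(T,\eta)$ and $(T',\eta')$.
Let $z_\varepsilon$ and $z_\varepsilon'$ be the two mollified fields, seen as functions of $y=(t,x)$.
If $x\neq x'$, then $\E z_\varepsilon(y)z'_\varepsilon(y')\to C(y-y')$ by continuity.
On compact sets this covariance is $O(\ell(x-x'))$ uniformly in $\varepsilon$, because $|\eta_\varepsilon|*\ell\lesssim\ell$.
The two fields have variances exactly $c_\varepsilon^\eta$ and $c_\varepsilon^{\eta'}$.
Wick's theorem and dominated convergence thus give, for $\psi\in C_c^\infty(\R^3)$,
\[
\E\big[\dual{H_k(z_\varepsilon;c^\eta_\varepsilon),\psi}\dual{H_k(z'_\varepsilon;c^{\eta'}_\varepsilon),\psi}\big]\to k!\iint C(y-y')^k\psi(y)\psi(y')\diff y\diff y' .
\]
The right-hand side is the same when the two pairs are equal.
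So the difference of the two approximations tends to zero in mean square, and the limits $\wick{z^k}$ agree.

On a compact set, these almost sure statements concern only $z|_{D_R}$ for some $R$, and so only the data on $B_R$.
They therefore hold for locally absolutely continuous data.

Finally, $\eta_\varepsilon*w_\theta\to w_\theta$ in $\Cc^{1/4}_\loc$, locally uniformly in $\theta$.
By \eqref{eq:taylor} and \eqref{eq:product}, the Wick powers of $u$ along $(T,\eta)$ exist and equal $\sum_j\binom kj\wick{z^j}\,w^{k-j}$.
By Lemma~\ref{thm:embedding} this does not depend on $(T,\eta)$.
\end{proof}

\subsection{Gibbs measures with a cutoff}

For $\chi\in C_c^\infty(\R^2;[0,1])$ we define the probability measure
\[
\diff\mu_\chi\coloneqq\mathcal Z_\chi^{-1}\exp\Big({-\int\chi\,\wick{P(\phi)}\diff x}\Big)\diff\nu .
\]
We use two classical facts \cite[Chapters~8 and~9]{GJ}.
First, the density is in $L^p(\nu)$ for every $p<\infty$, so Lemma~\ref{thm:gff} also holds under $\mu_\chi$.
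Second, for $h\in C_c^\infty$ and a smooth cylinder function $\Theta$ with bounded derivatives,
\begin{equation}\label{eq:ibp}
\E_{\mu_\chi}\big[\Theta\,\dual{\mathcal E(\phi),h}\big]=\E_{\mu_\chi}[D_h\Theta],\qquad\mathcal E(\phi)\coloneqq(m^2-\Delta)\phi+\chi\,\wick{P'(\phi)} ,
\end{equation}
where $D_h$ is the derivative in the direction $h$.

\begin{lemma}[Local comparison]\label{thm:dlr}
Let $\mu$ be a Gibbs measure for $P$, and let $0<r<R$.
There are a cutoff $\chi$ equal to $1$ on $B_R$ and a probability density $g$ with respect to $\mu_\chi$ such that
\begin{itemize}
\item $g$ depends only on the field in $\{|x|>r\}$, and
\item $\mu$ and $g\mu_\chi$ have the same restriction to $B_R$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a square $S\supset B_R$ and $\chi=1$ near $S$.
By the Markov property of $\nu$, the restriction of $\mu_\chi$ to $S$ also has the form \eqref{eq:dlr}, with a strictly positive boundary factor $\psi_S'$.
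We take $g=\psi_S/\psi'_S$.
\end{proof}

\section{Invariance on spacelike surfaces}\label{sec:surfaces}

\subsection{Solutions and uniqueness}

\begin{definition}[Solution]\label{def:solution}
Let $\chi\in C^\infty(\R^2)$. A \emph{solution with coupling $\chi$} is $u\in C^1(\R;\Dd(\R^2))$ such that
\begin{itemize}
\item for each $k<\deg P$, the functions $H_k(\rho_\varepsilon*u(t);c_\varepsilon)$ converge in $\Ww$ to a limit $\wick{u^k}$, and
\item $(\Box+m^2)u+\chi\,\wick{P'(u)}=0$ in $\Dd(\R^3)$.
\end{itemize}
A solution of \eqref{eq:nlw} is a solution with coupling $1$.
\end{definition}

The set of solutions of \eqref{eq:nlw} is invariant under space-time translations and rotations.
The definition does not refer to a linear evolution.
For the data in Theorem~\ref{thm:surfaces}, Lemma~\ref{thm:duhamel} and the proof of Theorem~\ref{thm:covariance} show that solutions have the mild form used in \cite{BL,OT}.

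\begin{lemma}[Uniqueness and finite speed of propagation]\label{thm:unique}
Let $u$ and $u'$ be solutions with couplings $\chi$ and $\chi'$.
If the couplings and the data agree on $B_R$, then $u=u'$ on $D_R$.
\end{lemma}
\begin{proof}
By symmetry we consider $D\coloneqq D_R\cap\{t>0\}$. Put
\[
f\coloneqq\chi\,\wick{P'(u)}-\chi'\,\wick{P'(u')},\qquad w\coloneqq-K*(\I_{\{t>0\}}f).
\]
By Lemma~\ref{thm:duhamel}, $w\in\Cc^{3/10}_\loc$ and $u-u'=w$ on $D$.
We apply \eqref{eq:taylor} to the mollified fields and pass to the limit with \eqref{eq:product}. This gives $f=Qw$ on $D$, where
\[
Q\coloneqq\chi\sum_{j\geq1}\frac1{j!}\wick{P^{(j+1)}(u')}\,w^{j-1}\in\Ww .
\]
Take $\zeta\in C_c^\infty(\R^2)$ equal to $1$ on $B_R$. On $L^\infty([0,R];\Cc^{1/4})$ define the linear operator
\[
\mathcal KW(t)\coloneqq-\int_0^tK(t-s)*\big(\zeta Q(s)W(s)\big)\diff s .
\]
By Lemma~\ref{thm:kernel} and \eqref{eq:product}, its powers satisfy
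\[
\norm{\mathcal K^n}\leq\frac1{n!}\Big(C\int_0^R\norm{\zeta Q(s)}_{\Cc^{-\kappa}}\diff s\Big)^n\to0 .
\]
The restriction of $\mathcal KW$ to $D$ depends only on the restriction of $W$ to $D$.
For $W=\zeta w$ we have $W=\mathcal KW$ on $D$, and hence $W=\mathcal K^nW$ on $D$ for all $n$. Thus $w=0$ on $D$.
\end{proof}

\begin{remark}[Measurability]
The solutions form a Borel subset of the standard Borel space $\Dd(\R^3)$, and the map from a solution to its data is Borel and injective.
By the Lusin--Souslin theorem \cite[Section~15]{Kechris}, the flow $\Phi_t$ is a Borel group on a Borel set of data.
In the same way, $u|_{D_R}$ is a measurable function of the data on $B_R$.
\end{remark}

\subsection{Liouville equation along a foliation}

Fix a cutoff $\chi$ and a foliation $T$. We write
\[
N\coloneqq\partial_\theta T,\qquad a\coloneqq\nabla_xT,\qquad\sigma\coloneqq1-|a|^2,
\]
so that $\partial_\theta a=\nabla N$.
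Let $\phi=u_\theta$ and $\pi=(\partial_tu)_\theta$, and introduce the momentum $p\coloneqq\sigma\pi+a\cdot\nabla\phi$.
Then $(\nabla u)_\theta=\nabla\phi-a\pi$.
For a test function $\psi$ with pullback $\tilde\psi$, the change of variables gives
\[
\int(-\partial_tu\,\partial_t\psi+\nabla u\cdot\nabla\psi)\diff x\diff t
=\int\big({-p\,\partial_\theta\tilde\psi}+N(\nabla\phi-a\pi)\cdot\nabla\tilde\psi\big)\diff x\diff\theta .
\]
Thus the equation, with the nonlinearity computed on the leaves, becomes
\begin{equation}\label{eq:system}
\begin{aligned}
\partial_\theta\phi&=N\pi,\\
\partial_\theta p&=\nabla N\cdot\nabla\phi-\dv(Na\pi)-N\mathcal E(\phi),
\end{aligned}
\end{equation}
where $\pi=(p-a\cdot\nabla\phi)/\sigma$.
We denote the right-hand side by $X_\theta(\phi,p)$.
In it, $\wick{P'(\phi)}$ means the limit of $P'(\rho_\varepsilon*\phi;c_\varepsilon)$ where this exists, and zero elsewhere.

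Let $\mu^\theta$ be the law of $(\phi,p)$ when $\phi$ has law $\mu_\chi$ and $\pi=\sigma^{-1/2}\xi$, with $\xi$ an independent white noise.

\begin{lemma}[Liouville equation]\label{thm:liouville}
Let $\Psi$ be a function of $\dual{\phi,f_i}$ and $\dual{p,f_i}$ for finitely many $f_i\in C_c^\infty(\R^2)$.
Assume that it is smooth and bounded, with bounded derivatives. Then
\[
\frac{\mathrm d}{\mathrm d\theta}\int\Psi\diff\mu^\theta=\int D_{X_\theta}\Psi\diff\mu^\theta .
\]
\end{lemma}
\begin{proof}
We write $\Psi_i$ and $\Psi_{j'}$ for the derivatives with respect to $\dual{\phi,f_i}$ and $\dual{p,f_j}$, and sum over repeated indices.
Given $\phi$, the variables $\dual{p,f_j}$ are Gaussian with mean $\dual{a\cdot\nabla\phi,f_j}$ and covariance $\int\sigma f_jf_k$.
Since $\partial_\theta\sigma=-2a\cdot\nabla N$, the left-hand side equals
\begin{equation}\label{eq:lhs}
\E\Big[\Psi_{j'}\dual{\nabla N\cdot\nabla\phi,f_j}-\Psi_{j'k'}\int(a\cdot\nabla N)f_jf_k\Big].
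\end{equation}
By \eqref{eq:system}, the right-hand side equals
\begin{equation}\label{eq:rhs}
\E\Big[\Psi_i\dual{\pi,Nf_i}+\Psi_{j'}\Big(\dual{\nabla N\cdot\nabla\phi,f_j}+\dual{\pi,Na\cdot\nabla f_j}-\dual{\mathcal E(\phi),Nf_j}\Big)\Big].
\end{equation}
We integrate by parts in $\xi$ at fixed $\phi$, and by \eqref{eq:ibp} in $\phi$ at fixed $\xi$.
For a cylinder function $\Theta$ of the same kind, this gives
\begin{align*}
\E[\Theta\dual{\pi,h}]&=\E\Big[\Theta_{k'}\int f_kh\Big],\\
\E[\Theta\dual{\mathcal E(\phi),h}]&=\E\Big[\Theta_i\int f_ih+\Theta_{k'}\int f_k\,a\cdot\nabla h\Big].
\end{align*}
When we insert these in \eqref{eq:rhs}, the two terms $\Psi_{ij'}\int Nf_if_j$ cancel.
The remaining second-order term is
\[
\Psi_{j'k'}\int f_k\big(Na\cdot\nabla f_j-a\cdot\nabla(Nf_j)\big)=-\Psi_{j'k'}\int(a\cdot\nabla N)f_jf_k ,
\]
which is the one in \eqref{eq:lhs}.
\end{proof}

\begin{theorem}[Superposition principle; {\cite[Theorem~7.1]{AT}}]\label{thm:superposition}
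Let $(\mu^\theta)_{\theta\in[0,1]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$.
Let $X$ be a time-dependent Borel vector field, each component of which is integrable with respect to $\diff\mu^\theta\diff\theta$.
Assume that the Liouville equation of Lemma~\ref{thm:liouville} holds for smooth bounded cylinder functions with bounded derivatives.
Then there is a random continuous path with marginals $\mu^\theta$ that almost surely solves $\dot y=X_\theta(y)$ in integral form in each coordinate.
\end{theorem}

The same then holds for $\theta\in\R$.
Indeed, we can join the paths on consecutive unit intervals, conditionally independently given their common endpoints.

\begin{theorem}[Invariance with a cutoff]\label{thm:cutoff}
Let the data be sampled from the product of $\mu_\chi$ and white noise.
Then there is almost surely a solution with coupling $\chi$.
For every $\tau\in C_c^\infty(\R^2)$ with $|\nabla\tau|<1$, it satisfies the conclusions of Theorem~\ref{thm:surfaces} with $\phi$ sampled from $\mu_\chi$.
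\end{theorem}
\begin{proof}
We use the foliation $T(\theta,x)=\theta+b(\theta)\tau(x)$.
Here $b$ is smooth, takes values in $[0,1]$, vanishes for $\theta\leq1$, and equals $1$ for $\theta\geq\theta_0$.
We take $\theta_0$ so large that we can have $|b'|\norm\tau_\infty\leq1/2$.

The measures $\mu^\theta$ live on $H^{-1}_\loc\times H^{-2}_\loc$, and $X_\theta$ maps this space to $H^{-3}_\loc\times H^{-3}_\loc$.
By Lemma~\ref{thm:gff}, the local norms of $X_\theta$ have $\mu^\theta$-expectations that are locally bounded in $\theta$.
We embed these spaces in $\R^{\mathbb N}$ by a countable dense set of test functions.
Lemma~\ref{thm:liouville} and Theorem~\ref{thm:superposition} then give a random path $(\phi_\theta,p_\theta)$ with marginals $\mu^\theta$.

By Fubini, $X_\theta(\phi_\theta,p_\theta)$ is almost surely locally integrable in $\theta$ with values in $H^{-3}_\loc\times H^{-3}_\loc$.
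So the path is continuous in this space and solves \eqref{eq:system} there.
In particular $\pi_\theta$ is continuous in $\Dd(\R^2)$, and $\phi_\theta$ is $C^1$.

Let $u$ be the distribution with $u_\theta=\phi_\theta$.
Each $\phi_\theta$ has law $\mu_\chi$, so by Lemma~\ref{thm:gff} $u$ has Wick powers along $(T,\rho)$.
Equation \eqref{eq:system} says that $(\Box+m^2)u=-f$, where $f\in\Ww(T)$ is $\chi\,\wick{P'(u)}$ computed along $(T,\rho)$.
Lemma~\ref{thm:duhamel} gives $u=z+w$ with $w\in\Cc^{3/10}_\loc(\R^3)$, and the data of $z$ has law $\mu^0$.
We can therefore apply Theorem~\ref{thm:covariance}.
It shows that $u$ also has Wick powers along the flat foliation, and that they are the same distributions.
In particular $f\in\Ww$, so $u\in C^1(\R;\Dd)$ by the Duhamel formula.
Hence $u$ is a solution with coupling $\chi$, and its data has law $\mu^0$, the product of $\mu_\chi$ and white noise.

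By Lemma~\ref{thm:unique}, the law $\Prob_\chi$ of $u$ does not depend on $T$.
For $\tau=0$ all the marginals equal $\mu^0$, so $\Prob_\chi$ is invariant under time translations.
For general $\tau$, the leaves with $\theta>\theta_0$ are the surfaces $t=\tau(x)+\theta$.
On them $u$ is $C^1$ in $\theta$, and its Cauchy data has the law in \eqref{eq:surface law}.
Translation in time finishes the proof.
\end{proof}

\subsection{Removing the cutoff}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
For each integer $R$, take a cutoff $\chi_R$ from Lemma~\ref{thm:dlr}.
On $B_R$, the law of $(\phi,\xi)$ is absolutely continuous with respect to the product of $\mu_{\chi_R}$ and white noise.
By Theorem~\ref{thm:cutoff}, there is almost surely a solution $u^R$ with coupling $\chi_R$ whose data agrees with $(\phi,\xi)$ on $B_R$.
By Lemma~\ref{thm:unique}, the restrictions $u^R|_{D_R}$ are consistent.
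Definition~\ref{def:solution} is local, so they define a solution $u$ of \eqref{eq:nlw}, which is unique by the same lemma.

Suppose first that $\tau$ is supported in $B_r$.
Let $R>r$, and take $\chi$ and $g$ from Lemma~\ref{thm:dlr}.
By Lemma~\ref{thm:unique}, $u|_{D_R}$ has the same law as under the measure $g(u(0))\Prob_\chi$.
Since $R$ is arbitrary, the $C^1$ property follows from Theorem~\ref{thm:cutoff}.

We have $|\tau(x)|\leq(r-|x|)_+$, so the part of the surface above $B_R$ lies in $D_R$.
The surface coincides with $\{t=0\}$ where $|x|>r$, and therefore
\[
g(u(0))=g\big(u(\tau(\cdot),\cdot)\big).
\]
By Theorem~\ref{thm:cutoff}, the Cauchy data on the surface under $g(u(0))\Prob_\chi$ thus has the form \eqref{eq:surface law}, with $\phi$ sampled from $g\mu_\chi$.
On $B_R$ this measure agrees with $\mu$. We let $R\to\infty$.

For general $\tau$ the claims are local in $x$.
So it suffices to find, for each $R$, a compactly supported $\tau'$ with $|\nabla\tau'|<1$ and $\tau'=\tau$ on $B_R$.
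Let $F\colon\R^2\to B_{2R}$ be smooth, $1$-Lipschitz, and equal to the identity on $B_R$.
Then $\tau\circ F$ is bounded and $\sup|\nabla(\tau\circ F)|<1$.
We multiply it by a sufficiently slowly varying cutoff.
\end{proof}

\section{Lorentz covariance}\label{sec:lorentz}

Fix $|v|<1$ and write $A=A_v$. The Lorentz transformation to the frame moving with velocity $v$ is
\[
\Lambda(t,x)\coloneqq\big(\gamma(t-v\cdot x),\,A(x-vt)\big).
\]
It turns the mollifier $\rho$ into $\eta\coloneqq\gamma^{-1}\rho\circ A^{-1}$, which changes the Wick constant by a finite amount.

\begin{lemma}[Difference of Wick constants]\label{thm:constants}
We have $c_\varepsilon-c_\varepsilon^\eta\to\delta_v$.
\end{lemma}
\begin{proof}
Write $\hat\rho(k)=r(|k|)$, so that $\hat\eta(k)=r(|Ak|)$.
Let $\ell_\alpha\coloneqq(\gamma^2\cos^2\alpha+\sin^2\alpha)^{1/2}$.
In polar coordinates, after rescaling the radial variable by $\ell_\alpha$,
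\[
c_\varepsilon-c^\eta_\varepsilon=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^\infty r(\varepsilon s)^2\Big(\frac s{m^2+s^2}-\frac s{m^2\ell_\alpha^2+s^2}\Big)\diff s\diff\alpha .
\]
By dominated convergence the inner integral tends to $\log\ell_\alpha$.
The average of $\log\ell_\alpha$ over the circle is $\log\frac{1+\gamma}2$.
\end{proof}

\begin{theorem}[Moving states are Lorentz transforms]\label{thm:lorentz}
Let $\mu$ be a Gibbs measure for $P_v$.
Let $u'$ be the solution from Theorem~\ref{thm:surfaces}, for the polynomial $P_v$ and the measure $\mu$.
Then $u\coloneqq u'\circ\Lambda$ is almost surely a solution of \eqref{eq:nlw} for the polynomial $P$, and its data has law $\vec\mu_v$.
\end{theorem}
\begin{proof}
Consider the foliation $T(\theta,x')=\theta-v\cdot x'$. A direct computation gives
\begin{equation}\label{eq:boost}
u(t,x)=u'_{t/\gamma}\big(A(x-vt)\big).
\end{equation}
By Theorem~\ref{thm:surfaces}, $\theta\mapsto u'_\theta$ is $C^1$, and hence $u\in C^1(\R;\Dd)$.
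At $\theta=0$, the pair $(u'_\theta,\partial_\theta u'_\theta)$ has the law of $(\phi,\gamma\xi')$, where $\xi'$ is an independent white noise.
Differentiating \eqref{eq:boost}, we see that the data of $u$ has the law of
\[
u_0=\phi\circ A,\qquad u_1=\xi'\circ A-v\cdot\nabla u_0 .
\]
Since $\det A=\gamma$, the field $\xi'\circ A$ is $\gamma^{-1/2}$ times a white noise. Thus this law is $\vec\mu_v$.

By Lemma~\ref{thm:duhamel} and Theorem~\ref{thm:covariance}, $u'$ has Wick powers along $(T,\eta)$, and they are the distributions $\wick{(u')^k}$ that appear in its equation.
By \eqref{eq:boost},
\[
(\rho_\varepsilon*u(t))(x)=(\eta_\varepsilon*u'_{t/\gamma})\big(A(x-vt)\big).
\]
For any polynomial $Q$ we have $Q(y;c_\varepsilon)=Q_\varepsilon(y;c_\varepsilon^\eta)$, where $Q_\varepsilon\coloneqq Q(\cdot\,;c_\varepsilon-c_\varepsilon^\eta)$.
By Lemma~\ref{thm:constants}, the coefficients of $Q_\varepsilon$ converge to those of $Q(\cdot\,;\delta_v)$.
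So the Wick powers of $u$ in Definition~\ref{def:solution} converge in $\Ww$, and
\[
\wick{P'(u)}=\wick{P_v'(u')}\circ\Lambda .
\]
The claim follows because $\Box+m^2$ commutes with composition by $\Lambda$.
\end{proof}

\section{Mixing}\label{sec:mixing}

Let $\mu$ be a pure Gibbs measure for some polynomial.
Let $\Prob$ be the law of the corresponding solution $u'$ at rest, given by Theorem~\ref{thm:surfaces}.
By that theorem and uniqueness, $\Prob$ is invariant under space-time translations and under the spatial rotations $O_\alpha$.
It is ergodic under spatial translations, since $\mu$ is ergodic and white noise is mixing.

For $y=(t,x)$ we define unitary operators on $L^2(\Prob)$ by
\[
U(y)f(u')\coloneqq f(u'(\cdot+y)),\qquad V(\alpha)f(u')\coloneqq f(u'\circ O_\alpha).
\]
They are strongly continuous, as one checks on the functions $\exp(i\dual{u',\psi})$.
They preserve products and satisfy
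\begin{equation}\label{eq:commute}
V(\alpha)U(y)=U(O_\alpha y)V(\alpha).
\end{equation}
We write $L^2_0$ for the mean-zero functions.

\subsection{Decorrelation away from the time axis}

\begin{lemma}[Two-point mixing and spectrum]\label{thm:spectrum}
Let $y_n=(t_n,x_n)$ with $|x_n|\to\infty$. Then $U(y_n)\to0$ weakly on $L_0^2$.
If $y=(t,x)$ with $x\neq0$, then the group $s\mapsto U(sy)$ has absolutely continuous spectrum on $L_0^2$.
\end{lemma}
\begin{proof}
The eigenfunctions of the compact group $V$ span a dense subspace of $L^2_0$.
Both claims define closed subspaces, so it suffices to consider one eigenfunction $f$.
Let $\varsigma$ be its spectral measure:
\[
\dual{U(t,x)f,f}=\int e^{i(\omega t+k\cdot x)}\diff\varsigma(\omega,k).
\]
By \eqref{eq:commute}, $\varsigma$ is invariant under rotations of $k$.
By ergodicity, it gives no mass to $\{k=0\}$.
Averaging over the direction of $k$ yields
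\[
\sup_t|\dual{U(t,x)f,f}|\leq\int\big|J_0(|k||x|)\big|\diff\varsigma\to0\qquad\text{as }|x|\to\infty,
\]
where $J_0$ is the Bessel function.
So $\dual{U(y_n)f,U(y')f}\to0$ for every fixed $y'$.
Since $U(y_n)f$ lies in the closed span of the vectors $U(y')f$, it tends weakly to zero.

The spectral measure of $f$ for $U(sy)$ is the image of $\varsigma$ under $(\omega,k)\mapsto\omega t+k\cdot x$.
For fixed $\omega$ and $|k|>0$, the uniform measure on the circle is mapped to an arcsine law.
A mixture of arcsine laws is absolutely continuous.
\end{proof}

\begin{theorem}[Clustering uniformly in time]\label{thm:abstract mixing}
Let $y_n^j=(t_n^j,x_n^j)$, $1\leq j\leq k$, satisfy $|x_n^i-x_n^j|\to\infty$ for $i\neq j$. The times are arbitrary.
Then for bounded measurable $f_1,\dots,f_k$,
\[
I_n\coloneqq\E\prod_{j=1}^kU(y_n^j)f_j\to\prod_{j=1}^k\E f_j .
\]
\end{theorem}
\begin{proof}
We use induction on $k$; the case $k=1$ is trivial.
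We may assume that the $f_j$ are real and that $y_n^1=0$, and we may pass to subsequences.
Let $r_n\coloneqq\max_j|x_n^j|$, which tends to infinity. We may assume that $O_{\pi/2}x_n^j/r_n\to w_j$ for each $j$.
The set $J\coloneqq\{j\colon w_j\neq0\}$ is nonempty and does not contain $1$.

Fix $s$ and rotate by the angle $s/r_n$.
Then $O_{s/r_n}x_n^j-x_n^j\to sw_j$, while $V(s/r_n)f_j\to f_j$ in $L^2$.
By \eqref{eq:commute} and invariance,
\[
I_n=\E\prod_{j=1}^kU(y_n^j)U(0,sw_j)f_j+o(1).
\]
Averaging over $s\in[0,S]$, we get $I_n=\E[F_nG_n]+o(1)$, where
\[
F_n\coloneqq\prod_{j\notin J}U(y_n^j)f_j,\qquad G_n\coloneqq\frac1S\int_0^S\prod_{j\in J}U(y_n^j)U(0,sw_j)f_j\diff s .
\]
Both products have fewer than $k$ factors. Put $g\coloneqq\prod_{j\in J}\E f_j$.
The induction hypothesis gives $\E F_n\to\prod_{j\notin J}\E f_j$ and $\E G_n\to g$, as well as
\[
\E G_n^2\to\frac1{S^2}\int_0^S\!\!\int_0^S\prod_{j\in J}\E\big[f_j\,U(0,(s-s')w_j)f_j\big]\diff s\diff s' .
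\]
By Lemma~\ref{thm:spectrum}, the last expression tends to $g^2$ as $S\to\infty$.
Hence $\limsup_n\norm{G_n-g}_{L^2}$ is arbitrarily small for large $S$, and $I_n-g\E F_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Take $\Prob$ for the polynomial $P_v$.
Theorem~\ref{thm:lorentz} gives existence for $\vec\mu_v$-almost all data, and Lemma~\ref{thm:unique} gives uniqueness.
So the map from $u'$ to the data of $u'\circ\Lambda$ is an isomorphism between the probability spaces of $\Prob$ and $\vec\mu_v$.
Under it, $\Phi_t$ corresponds to translation by
\[
\Lambda(t,0)=(\gamma t,-\gamma vt).
\]
This translation preserves $\Prob$.
Since $v\neq0$, the remaining claims follow from Theorem~\ref{thm:abstract mixing} and Lemma~\ref{thm:spectrum}.
\end{proof}

\subsection{Convergence in total variation}

Let $\mathcal R$ be the generator of $V$.
Let $\E_{t,x,R}$ be the conditional expectation given the restriction of $(u'(t),\partial_tu'(t))$ to $B(x,R)$.

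\begin{theorem}[Distant windows are in equilibrium]\label{thm:window}
Let $\mu$ be massive, and let $f\in L^2_0$ be in the domain of $\mathcal R$.
Then for all $t\in\R$, $x\neq0$, and $R\geq1$,
\[
\norm{\E_{t,x,R}f}_{L^2}^2\lesssim\frac R{|x|}\big(\norm f_{L^2}^2+\norm{\mathcal Rf}_{L^2}^2\big).
\]
The constant depends only on $M$ in \eqref{eq:gap}.
\end{theorem}
\begin{proof}
We may assume that $|x|\geq2R$.
Place $L\coloneqq\lfloor|x|/2R\rfloor$ equally spaced points $x_j$ on the circle of radius $|x|$.
If $i$ and $j$ are at cyclic distance $l\geq1$, then $|x_i-x_j|\geq4|x|l/L\geq8Rl$.
The balls $B(x_i,R)$ and $B(x_j,R)$ thus lie in half-planes at distance at least $6l$.

At time $t$ the state has the law of $(\phi,\xi)$.
The white noise is independent on disjoint sets, so \eqref{eq:gap} also holds for functions of this pair.
For any $h\in L_0^2$, the functions $g_j\coloneqq\E_{t,x_j,R}h$ therefore satisfy
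\[
\Big\|\sum_jg_j\Big\|^2\leq C_M\sum_j\norm{g_j}^2,\qquad C_M\coloneqq1+2\sum_{l\geq1}e^{-6Ml}.
\]
Since $\sum_j\norm{g_j}^2=\dual{h,\sum_jg_j}$, it follows that $\sum_j\norm{g_j}^2\leq C_M\norm h^2$.

Rotations map balls to balls, so $\norm{\E_{t,x,R}V(\alpha)h}=\norm{\E_{t,O_{-\alpha}x,R}h}$.
Averaging the previous bound over the position of $x_1$ gives
\[
\frac1{2\pi}\int_0^{2\pi}\norm{\E_{t,x,R}V(\alpha)h}^2\diff\alpha\leq\frac{C_M}L\norm h^2 .
\]
We apply this with $h=f$ and $h=\mathcal Rf$.
It bounds the map $\alpha\mapsto\E_{t,x,R}V(\alpha)f$ in $H^1$ of the circle, with values in $L^2(\Prob)$.
The Sobolev inequality then bounds its value at $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
We identify the probability spaces of $\vec\mu_v$ and $\Prob$ as above, and we may assume that $R\geq1$.
The map $\Lambda$ sends the window $\{t\}\times B_R$ into the double cone $\Lambda(t,0)+D_{2\gamma R}$.
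By Lemma~\ref{thm:unique}, the state of $u$ in the window is a function of the state of $u'$ on $B(-\gamma vt,2\gamma R)$ at time $\gamma t$. Hence
\begin{equation}\label{eq:tv}
d(t,R)\leq\norm{\E_{\gamma t,-\gamma vt,2\gamma R}(f-1)}_{L^1}.
\end{equation}
If $f$ is in the domain of $\mathcal R$, Theorem~\ref{thm:window} bounds this by $C_f(R/|v|t)^{1/2}$.
Such densities are dense in $L^1$ among all densities, and conditional expectations are contractions in $L^1$.
This proves the first claim.

For the second claim we show that $f$ is in the domain of $\mathcal R$.
It suffices to prove $\norm{V(\alpha)f-f}_{L^2}\lesssim|\alpha|$.
By the Lipschitz assumption we only need this for $Z\coloneqq\dual{u(0),h}$ with $h\in C_c^\infty(\R^2)$.

In terms of $u$, the group $V$ acts by composition with the Lorentz transformations $\Lambda^{-1}O_\alpha\Lambda$.
Their generator is a vector field
\[
Y=(e\cdot x)\partial_t+(te+Bx)\cdot\nabla,
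\]
where $e\in\R^2$ and $B$ is an antisymmetric matrix.
Let $\zeta_n$ be a nonnegative approximate identity in time, supported in $[-1,1]$.
Put $\psi_n(t,x)\coloneqq\zeta_n(t)h(x)$ and $Z_n\coloneqq\dual{u,\psi_n}$. Then
\[
V(\alpha)Z_n-Z_n=\int_0^\alpha V(s)\dual{Yu,\psi_n}\diff s,
\]
and
\[
\dual{Yu,\psi_n}=\int\zeta_n(t)\Big(\dual{\partial_tu(t),(e\cdot x)h}-\dual{u(t),(te+Bx)\cdot\nabla h}\Big)\diff t .
\]
The last expression is bounded in $L^2$ uniformly in $n$, because $\vec\mu_v$ is invariant and has finite second moments.
Since $Z_n\to Z$ almost surely, Fatou's lemma gives $\norm{V(\alpha)Z-Z}_{L^2}\lesssim|\alpha|$.
\end{proof}

\end{document}
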